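# Mirror symmetry for quasimaps to instanton moduli spaces in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove 3d mirror symmetry for K-theoretic counts of twisted quasimaps from a curve of any genus to cyclic quiver varieties with constant dimension vector and arbitrary framing. The main case exchanges rank-$m$ instantons on $[\mathbb C^2/\mu_n]$ with rank-$n$ instantons on $[\mathbb C^2/\mu_m]$, and is the quasimap form of a duality predicted by Nekrasov and Okounkov. Both counts turn out to be one sum over periodic chains of matrices, evaluated in two different preferred directions. A pole cancellation shows that neither direction misses a term. The same cancellation proves Schimpf's completeness conjecture for the Bethe equations of $\operatorname{Hilb}(\mathbb C^2)$.

## 1 Introduction

In broad terms, our subject is the expectation that a count of membranes does not depend on the choice of M-theory circle. Take line bundles $L_1,\dots,L_4$ on a curve $C$ with product $K_C$, and form the Calabi–Yau fivefold
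$$[\operatorname{Tot}(L_1\oplus L_2)/\mu_n]\times_C[\operatorname{Tot}(L_3\oplus L_4)/\mu_m].$$
The proposal of Nekrasov and Okounkov [NO] says that its membranes may be counted by rank-$m$ sheaves on the first factor, or by rank-$n$ sheaves on the second. Such sheaves are quasimaps from $C$ to two moduli spaces of instantons. The prediction is then a case of 3d mirror symmetry [IS, dB], whose form for quasimaps of arbitrary genus is discussed in [BFK]. It exchanges degree-counting and equivariant variables, so each series must be summed before the two can be compared.

Gaiotto and Koroteev [GK] matched the Bethe equations of mirror quivers of finite type $A$, and Koroteev and Zeitlin [KZ] passed from these to instanton moduli spaces. For the counts themselves, Botta and Dinkins [BD] proved mirror symmetry of vertex functions in finite type $A$. Our result belongs to the last cell of this table.

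| | finite type $A$ | affine type $A$ |
|---|---|---|
| Bethe equations | [GK] | [KZ] |
| Quasimap counts | [BD] | Theorem 2.2 |

Theorem 2.2 holds for all $n$, $m$, instanton numbers, genera and degrees of the twisting bundles. The recent results known to us on fivefolds over a curve concern $n=m=1$: degree one in [GPS], and an exchange of circles for balanced local curves in [CE].

In practical terms, the paper is about changing a preferred direction. Liu [L] writes the partition function of a periodic diagram as a trace in two ways. He shows that they agree by passing to a parent object with no preferred direction and controlling its poles. Our proof has a similar shape, with a different parent object.

- Section 3 writes a quasimap count as a finite sum over Bethe roots. It then characterizes these roots by the cancellation of poles in a truncated, specialized $qq$-character.
- Section 4 introduces periodic chains of matrices $X,Y$ for which $XY-hYX$ has rank one. Diagonalizing $X$ gives the Bethe sum of one quiver, and diagonalizing $Y$ gives that of its mirror.

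The idea of letting fivebranes act on such pairs of matrices comes from [GK]. A matching of equations does not by itself match the counts. One must also show that the solutions selected by geometry on the two sides are the same, and that their weights agree. These are Theorems 4.3 and 4.6.

The pole cancellation has a separate application. Schimpf [S] expressed the cohomological stable pairs theory of local curves through Bethe roots indexed by partitions, and conjectured that these are the only fully admissible solutions. This is Theorem 3.5.

We work throughout in the orbifold stability chamber. We do not compare with sheaves on crepant resolutions, and we do not treat non-constant dimension vectors or vertex functions.

## 2 Quasimap counts

### 2.1 The geometric definition

**2.1.1.** A *diagram* $\mathcal D$ is an oriented circle carrying $n\ge1$ *N-marks* and $m\ge1$ *D-marks*. They stand for NS5- and D5-branes. "Right" means along the orientation.

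Label the N-marks in order by $j\in\mathbb Z/n$, and call the arc from $j$ to $j+1$ the *vertex* $j$. The D-mark $k\in\{1,\dots,m\}$ lies on a vertex $c(k)$, and $m_j$ is the number of D-marks on vertex $j$.

Our target is the Nakajima variety of the cyclic quiver with dimension vector $(d,\dots,d)$ and framing $(m_j)$. Stability means that the framing generates. For framing $(m,0,\dots,0)$, it is a moduli space of framed rank-$m$ instantons on $[\mathbb C^2/\mu_n]$.

**2.1.2.** Let $C$ be a smooth connected complex projective curve of genus $g$. Choose line bundles $L_1,\dots,L_4$ with $L_1L_2L_3L_4\cong K_C$. Choose also a line bundle $A_k$ for each D-mark and a line bundle $B_j$ for each N-mark.

Give these bundles the torus weights $t_i$, $a_k$, $b_j$. The only relation is $t_1t_2t_3t_4=1$, which we also impose on square roots. Put
$$h=t_1t_2,\qquad z_j=t_3^{m_j}\,b_{j+1}/b_j,\qquad \langle x\rangle=x^{1/2}-x^{-1/2}.$$
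The $z_j$ are algebraically independent over $\Bbbk=\overline{\mathbb Q(t_1,t_2,a_1,\dots,a_m)}$.

**2.1.3.** A *twisted quasimap* consists of rank-$d$ bundles $V_j$ on $C$ and maps
$$V_{j-1}\to V_jL_1,\qquad V_j\to V_{j-1}L_2,\qquad A_k^\vee\to V_{c(k)},\qquad V_{c(k)}\to A_k^\vee L_1L_2 .$$
They must satisfy the moment map equations and be stable at the generic point of $C$. The moduli space $\mathsf{QM}$ has a perfect obstruction theory [CKM, Di, O]. Its virtual tangent bundle is $Rp_*\mathcal T$, where $p$ is the projection along $C$ and
$$\mathcal T=\sum_k\big(V_{c(k)}A_k+V_{c(k)}^\vee A_k^\vee L_1L_2\big)+\sum_j\big(V_jV_{j-1}^\vee L_1+V_{j-1}V_j^\vee L_2-V_jV_j^\vee(1+L_1L_2)\big).\tag{2.1}$$
The torus $\mathsf T$ with coordinates $t_1,t_2,a_k$ acts on $\mathsf{QM}$. The remaining bundles enter through the twist
$$\mathcal E=\bigotimes_k\det Rp_*\big(V_{c(k)}A_k(L_3-L_4)\big)^{1/2}\otimes\bigotimes_j\det Rp_*\big((V_{j-1}-V_j)(B_j-1)\big).$$
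Its first factor is the twist of [NO].

**Definition 2.1.** Summing over the degrees of the $V_j$, set
$$Z_d(\mathcal D)=\sum(-1)^{\sum_k\chi(V_{c(k)}A_kL_3)}\,\chi\big(\mathsf{QM},\mathcal O^{\rm vir}\otimes K_{\rm vir}^{1/2}\otimes\mathcal E\big).$$

As usual, the Euler characteristic is defined by localization and virtual Riemann–Roch [FG]. It equals
$$\int_{[\mathsf{QM}^{\mathsf T}]^{\rm vir}}\frac{\hat A(T^{\rm fix})\operatorname{ch}\mathcal E}{\langle N^{\rm vir}\rangle},\tag{2.2}$$
where $\langle\,\cdot\,\rangle$ and $\hat A$ are the multiplicative classes given on a Chern root $x$ by $\langle e^x\rangle$ and $x/\langle e^x\rangle$. After substituting $t_4=1/(ht_3)$, the count $Z_d$ is a monomial times a power series in the $z_j$ over $\Bbbk$.

### 2.2 The duality

**2.2.1.** The *mirror diagram* $\mathcal D^!$ is obtained by swapping the two kinds of marks and reversing the orientation. Every mark keeps its line bundle, so the $A_k$ and $B_j$ trade roles. We also replace $(L_1,L_2,L_3,L_4)$ by $(L_3,L_4,L_1,L_2)$. Weights stay attached to their bundles, so $h$ becomes $h^{-1}$.

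**Theorem 2.2.** *For all the data above, $Z_d(\mathcal D)$ is the expansion of a rational function of the $t_i^{1/2}$, $a_k$, $b_j$. As rational functions,*
$$Z_d(\mathcal D)=(-1)^{d(n+m)\deg(L_1L_2)}\,Z_d(\mathcal D^!).$$

When all D-marks are adjacent, this is the exchange of $n$ and $m$ described in the introduction.

**Example 2.3.** Let $C=\mathbb P^1$ and $(L_i)=(\mathcal O(-1),\mathcal O,\mathcal O(-1),\mathcal O)$, with $A_k$ and $B_j$ of degree zero. For $d=1$, Proposition 3.1 below gives $-1/(\langle t_2\rangle\langle t_4^2\rangle)$ when $(n,m)=(1,2)$. For the mirror it gives $1/(\langle t_2\rangle\langle t_4^2\rangle)$.

## 3 Bethe roots

### 3.1 An explicit formula

**3.1.1.** Let $y=(y_{j\alpha})$, with $j\in\mathbb Z/n$ and $1\le\alpha\le d$, have nonzero entries. Put
$$Q_j(u)=\prod_\alpha(u-y_{j\alpha}),\qquad \Lambda_j(u)=\prod_{c(k)=j}(u-a_k),\qquad \delta_j=\prod_\alpha y_{j\alpha},\qquad x_k=\delta_{c(k)}/a_k^d .$$
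Call $y$ *admissible* if none of the following products vanishes:
$$I_k=\prod_\alpha\Big\langle\frac{a_k}{y_{c(k)\alpha}}\Big\rangle,\qquad J_k=\prod_\alpha\Big\langle\frac{hy_{c(k)\alpha}}{a_k}\Big\rangle,\qquad \Delta_j=\prod_{\alpha\ne\beta}\Big\langle\frac{y_{j\alpha}}{y_{j\beta}}\Big\rangle,$$
$$R_j^+=\prod_{\alpha,\beta}\Big\langle\frac{t_1y_{j-1,\alpha}}{y_{j\beta}}\Big\rangle,\qquad R_j^-=\prod_{\alpha,\beta}\Big\langle\frac{t_2y_{j\beta}}{y_{j-1,\alpha}}\Big\rangle,\qquad R_j^0=\prod_{\alpha,\beta}\Big\langle\frac{hy_{j\alpha}}{y_{j\beta}}\Big\rangle .$$
The *Bethe equations* are $P_{j\alpha}=1$, where
$$P_{j\alpha}=-z_j\,\frac{\Lambda_j(hu)\,Q_{j-1}(t_2u)\,Q_{j+1}(t_1u)\,Q_j(u/h)}{\Lambda_j(u)\,Q_{j-1}(u/t_1)\,Q_{j+1}(u/t_2)\,Q_j(hu)}\bigg|_{u=y_{j\alpha}}.\tag{3.1}$$
Solutions are taken up to permutations of the roots of each $Q_j$. Define $H=\det(\partial\log P/\partial\log y)$ and
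$$\begin{aligned}W={}&\prod_k I_k^{-\chi(A_k)}J_k^{-\chi(A_k^\vee L_1L_2)}\big(-t_3^{1/2}\big)^{d\chi(A_kL_3)}\,t_4^{-d\chi(A_kL_4)/2}\,x_k^{(\chi(L_4)-\chi(L_3))/2}\\&\times\prod_j (R_j^+)^{-\chi(L_1)}(R_j^-)^{-\chi(L_2)}(R_j^0)^{\chi(L_1L_2)}\Delta_j^{1-g}\,(\delta_j/\delta_{j-1})^{\deg B_j}.\end{aligned}\tag{3.2}$$

**3.1.2.** Let $\lambda$ be an $m$-tuple of Young diagrams. The box $\square$ in position $(r,s)$ of the $k$-th diagram, where $r,s\ge0$, has *colour* $c(k)+r-s$ and *weight* $y^0_\square=a_kt_1^rt_2^s$. Let $\Pi_d$ be the set of those $\lambda$ with $d$ boxes of each colour. The boxes of colour $j$ will index the roots of $Q_j$.

**Proposition 3.1.** *For each $\lambda\in\Pi_d$ there is an admissible solution $y^\lambda$ of the Bethe equations over $\Bbbk[[z]]$, with constant terms $y^0_\square$ and with $H(y^\lambda)\neq0$, such that*
$$Z_d(\mathcal D)=\sum_{\lambda\in\Pi_d}W(y^\lambda)\,H(y^\lambda)^{g-1}.$$

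Formulas of this shape are standard in physics [NS, BZ]. Schimpf [S] proved the cohomological one for $n=m=1$. We prove the proposition in the rest of this subsection.

**3.1.3.** On a $\mathsf T$-fixed quasimap the $V_j$ split into weight spaces. By generic stability, every weight has the form $(a_kt_1^rt_2^s)^{-1}$ with $r,s\geq0$. Hence the maps to $A_k^\vee L_1L_2$ vanish, and the two quiver maps commute. So the weight spaces are line bundles $V_\square$, indexed by the boxes of some $\lambda\in\Pi_d$.

The composite maps from the framing identify
$$V_\square=A_k^\vee L_1^{-r}L_2^{-s}(D_\square),$$
where the $D_\square$ are effective divisors increasing along rows and columns. This description holds in families. The fixed loci are therefore products of Monavari's double nested Hilbert schemes [Mo].

**3.1.4.** Write $\square^\leftarrow$, $\square^\downarrow$, $\square^\swarrow$ for the positions $(r-1,s)$, $(r,s-1)$, $(r-1,s-1)$. Set $D=0$ at positions with a negative coordinate. The *parent* of $\square$ is $\square^\leftarrow$ if $r>0$, and $\square^\downarrow$ otherwise.

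For non-negative integers $e=(e_\square)$, let $\mathcal S_e=\prod_\square C^{(e_\square)}$, with universal divisors $E_\square$. On $C\times\mathcal S_e$ define $D_\square=D_{\rm parent}+E_\square$, and put $\nu_\square=\deg D_\square$. For an *inner* box, meaning $r,s>0$, consider the vector bundle
$$\mathcal N_\square=p_*\big(\mathcal O(D_\square-D_{\square^\swarrow})|_{E_{\square^\downarrow}}\big)=Rp_*\mathcal O(D_\square-D_{\square^\swarrow})-Rp_*\mathcal O(D_\square-D_{\square^\downarrow}).\tag{3.3}$$

**Lemma 3.2.** *The fixed locus with data $(\lambda,\nu)$ is a closed subscheme of $\mathcal S_e$, possibly empty. On it $T^{\rm fix}=T\mathcal S_e-\sum\mathcal N_\square$, and its virtual class pushes forward to $\prod c_{\rm top}(\mathcal N_\square)$.*

*Proof.* The formula for $T^{\rm fix}$ is the weight-zero part of (2.1), combined with $TC^{(e)}=Rp_*(\mathcal O(E)-\mathcal O)$. Its rank is the linear function
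$$\operatorname{vd}(\nu)=\sum_\square(\nu_\square-\nu_{\square^\leftarrow}-\nu_{\square^\downarrow}+\nu_{\square^\swarrow}).$$
Suppose $\nu$ is the indicator function of a non-empty skew diagram $\lambda/\mu$. Then $\operatorname{vd}(\nu)$ is the number of its rows minus the number of overlapping pairs of adjacent rows, so it is at least $1$.

The multiplicities of the $D_\square$ at any point of $C$ form a sum of such indicators. So the divisors are supported on at most $\operatorname{vd}(\nu)$ points, and the fixed locus has dimension at most $\operatorname{vd}(\nu)$. Its virtual class is therefore its fundamental class.

Now impose the conditions $D_{\square^\downarrow}\le D_\square$ on $\mathcal S_e$, for the inner boxes in lexicographic order. When $\square$ is reached, $D_\square-D_{\square^\swarrow}$ is already effective. The new condition is the vanishing of its canonical section on $E_{\square^\downarrow}$, that is, of a section of $\mathcal N_\square$.

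Each intermediate locus is a nested scheme for a smaller $\lambda$, times symmetric products. By the bound above it is empty or has the expected dimension. So each section is regular, and the lemma follows. ∎

**3.1.5.** Let $\eta_\square$ and $\xi_\square$ be the restrictions of $[E_\square]$ and $[D_\square]$ to $\mathrm{pt}\times\mathcal S_e$. Let $\gamma_\square$ be the $(1,1)$ Künneth component of $[E_\square]$, and put $\theta_{\square\square'}=-\frac12p_*(\gamma_\square\gamma_{\square'})$. We use two standard facts.

First, let $\ell$ be $\mathcal O(\sum c_\square E_\square)$ times a line bundle from $C$. Grothendieck–Riemann–Roch gives $\operatorname{ch}Rp_*\ell=(\chi(\ell)-\theta_\ell)e^{c\cdot\eta}$, where $\theta_\ell=\sum c_\square c_{\square'}\theta_{\square\square'}$. So the multiplicative class defined by a series $f$ takes the value
$$f(c\cdot\eta)^{\chi(\ell)}\exp\big(-\theta_\ell\,(\log f)'(c\cdot\eta)\big).\tag{3.4}$$

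Second, for a series $F$ and a symmetric matrix $M$ of series in $\eta$,
$$\int_{\mathcal S_e}F\exp\Big(\sum M_{\square\square'}\theta_{\square\square'}\Big)=[\eta^e]\;F\det\big(1+\operatorname{diag}(\eta)M\big)^g.\tag{3.5}$$
Indeed, by [Ma], a monomial in the odd classes of a symmetric product contributes only if it consists of symplectic pairs, and each pair then acts as $\eta$. Each of the $g$ pairs thus produces the sum of the principal minors of $\operatorname{diag}(\eta)M$.

**3.1.6.** By Lemma 3.2, the integrand (2.2) becomes $\hat A(T\mathcal S_e)\prod\langle\mathcal N_\square\rangle\operatorname{ch}\mathcal E/\langle N^{\rm vir}\rangle$ on $\mathcal S_e$. Replace $\mathcal N_\square$ by $\kappa\mathcal N_\square$, for a new variable $\kappa$. The integrals become Laurent polynomials in $\kappa^{1/2}$, and (3.4) can now be applied separately to the two terms of (3.3).

Write (2.1), without its summands $-\mathcal O$, as a signed sum $\sum\epsilon_\ell\,\ell$ of line bundles. Set $y_\square=y^0_\square e^{-\xi_\square}$. Let $\omega_\ell$ be the monomial obtained from $\ell$ by sending $V_\square$ to $1/y_\square$ and the other bundles to their weights. Direct substitution gives
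$$(\text{sign})\cdot\operatorname{ch}\mathcal E\cdot\prod_\ell\langle\omega_\ell\rangle^{-\epsilon_\ell\chi(\ell)}=W\prod_\square P_\square^{\deg V_\square}.$$
A subscript $\kappa$ will indicate that $\omega_\ell$ is multiplied by $\kappa$ for the line bundles in (3.3).

The class $\hat A(T\mathcal S_e)$ supplies the extra factors $\eta_\square^{e_\square+1-g}\exp(-\theta_{\square\square}/\eta_\square)$. The change of variables from $\eta$ to $\xi$ is unimodular, so the determinant in (3.5) is $H_\kappa\prod\eta_\square$. The signed integral over $\mathcal S_e$ is therefore the constant term in $\eta$ of
$$\prod_\square\eta_\square\cdot W_\kappa H_\kappa^{\,g}\prod_\square P_{\kappa,\square}^{\deg V_\square}.$$

Raising $e_\square$ by one multiplies this by the product of $P_\kappa$ over $\square$ and its descendants. That product has the form $z^{(\square)}\phi_\square(\eta)/\eta_\square$. Here $z^{(\square)}$ is a non-constant monomial in the $z_j$, and $\phi_\square$ is an invertible power series over $\Bbbk(\kappa^{1/2})$.

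The Lagrange–Good formula [Go] states that
$$\sum_e[\eta^e]\,F\prod_\square\big(z^{(\square)}\phi_\square\big)^{e_\square}=\frac{F}{\det(\delta_{\square\square'}-\eta_{\square'}\partial_{\square'}\log\phi_\square)},$$
evaluated at the unique power series solution of $\eta_\square=z^{(\square)}\phi_\square(\eta)$. These equations are equivalent to $P_{\kappa,\square}=1$ for all $\square$, and the denominator is $H_\kappa\prod\eta_\square$.

So the contribution of $\lambda$ is $Z_{\lambda,\kappa}=W_\kappa H_\kappa^{g-1}$, evaluated at this solution. Inserting a polynomial in $\eta$ into the integrals multiplies the answer by its value at the solution.

**3.1.7.** It remains to set $\kappa=1$. The term $e=0$ of $Z_{\lambda,\kappa}$ is nonzero and independent of $\kappa$. Inserting $\eta_\square$ and dividing by $Z_{\lambda,\kappa}$ shows that the solution lies in $\Bbbk[\kappa^{\pm1/2}][[z]]$. Let $y^\lambda$ be its value at $\kappa=1$.

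We claim that $y^\lambda$ is admissible. The only factors $\langle\omega_\ell\rangle$ with zero constant term are $\langle e^{\xi_\square-\xi_{\square'}}\rangle$, where $\square'$ is one of $\square^\leftarrow,\square^\downarrow,\square^\swarrow$. Insert $\xi_\square-\xi_{\square'}$ at $\kappa=1$.

Fixed loci with $\nu_\square=\nu_{\square'}$ contribute nothing, since $D_\square=D_{\square'}$ on them. Every other $\nu$ is at least the indicator of the set of boxes weakly above and to the right of $\square$. For that indicator the fixed locus is $C$, and the inserted class has degree one. So the lowest-order term is nonzero, which proves the claim.

All our identities therefore specialize to $\kappa=1$. The solution does not depend on $C$, and for $g=0$ we get $Z_{\lambda}H=W$. Hence $H(y^\lambda)\ne0$, and Proposition 3.1 is proved. ∎

### 3.2 Pole cancellation

**3.2.1.** Put $z_j=\varepsilon z_j'$, with $z'_j$ new variables. Let $\Omega$ be the field of Puiseux series in $\varepsilon$ over $\overline{\Bbbk(z',b_0)}$, and let $\mathfrak m$ be the maximal ideal of its valuation ring. This field is algebraically closed. It contains $\Bbbk[[z]]$, and we regard all our parameters as elements of it by choosing a root $t_3=(\prod z_j)^{1/m}$.

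**3.2.2.** Let $Q_j\in\Omega[u]$ be monic of degree $d$ with nonzero roots. Set
$$F_j(u)=\frac{\Lambda_j(u)\,Q_{j-1}(u/t_1)\,Q_{j+1}(u/t_2)}{Q_j(u)\,Q_j(u/h)}.$$
There are unique series $S_{j,l}\in\Omega((u^{-1}))$ with $S_{j,0}=1$ and
$$S_{j,l}(u/h)-z_j\cdots z_{j+l-1}\,S_{j,l}(u)=F_{j+l-1}(u)\,S_{j,l-1}(u/t_1).\tag{3.6}$$

Iterating (3.6) writes $S_{j,l}$ as a sum over partitions with at most $l$ rows. It is a truncation of the $qq$-character [N], in the limit where that becomes a transfer matrix eigenvalue; compare [FJMM]. The recursion is also a form of the reproduction procedure of [MV].

**Definition 3.3.** The tuple $(Q_j)$ is *right regular* if every $Q_{j+l-1}S_{j,l}$ is a polynomial. It is *regular* if this also holds after reversing the order of the vertices and swapping $t_1$ with $t_2$.

**Proposition 3.4.** *Let $(Q_j)$ be regular. Then there is a $\lambda\in\Pi_d$ such that the roots of $Q_j$ lie one in each set $y^0_\square(1+\mathfrak m)$, for $\square$ of colour $j$. For each $\lambda$ there is at most one regular tuple.*

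**3.2.3.** *Proof.* For a nonzero rational function $f$, let $\operatorname{div}f$ be the image in $\Omega^\times/(1+\mathfrak m)$ of its divisor on $\Omega^\times$. Rescaling $u$ by $h$ preserves the Gauss norm of every radius. So for $z\in\mathfrak m$, the functions $f(u/h)-zf(u)$ and $f(u/h)$ have the same leading form at every radius, and hence the same $\operatorname{div}$.

We may thus drop the $z$-term of (3.6) when computing $\operatorname{div}$. The resulting product telescopes. The polynomial $(Q_{j+l-1}S_{j,l})(u/t_1t_2^l)$ therefore has the same $\operatorname{div}$ as
$$\frac{Q_{j-1}(u/t_1)\,Q_{j+l}(u/t_2^l)}{Q_j(u)}\prod_{s=0}^{l-1}\Lambda_{j+s}(u/t_2^s).\tag{3.7}$$
In particular, this $\operatorname{div}$ is effective. Let $\mu_j(x)$ be the multiplicity of $x$ in $\operatorname{div}Q_j$. Taking $l$ large gives
$$\mu_j(x)\le\mu_{j-1}(x/t_1)+\#\{(k,s): s\geq0,\ x=a_kt_2^s,\ c(k)-s=j\}.$$

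Iterating this inequality shows that $\mu_j\le1$, and that $\mu_j$ is supported on weights of boxes of colour $j$. The inequality also shows that the set of boxes that occur is closed under $\square\mapsto\square^\leftarrow$ for $r>0$. The reflected inequality gives closure under $\square\mapsto\square^\downarrow$ for $s>0$. So the boxes form some $\lambda\in\Pi_d$.

For uniqueness, fix $l>nd$ and treat the roots $y_\square$ as unknowns. The coefficients of $u^{-1},\dots,u^{-d}$ in $(Q_{j+l-1}S_{j,l})(u/t_1t_2^l)$ must vanish. These are $nd$ polynomial equations over the valuation ring, because $h^i-z$ is a unit for $z\in\mathfrak m$. Modulo $\mathfrak m$ they are the corresponding coefficients of (3.7).

Near $y^0$, the reduced equations are invertible combinations of the residues of (3.7) at the $y_\square$. Such a residue is a unit times $y_\square-t_1y_{\square^\leftarrow}$ if $r>0$, and a unit times $y_\square-a_kt_2^s$ if $r=0$. So the Jacobian is invertible modulo $\mathfrak m$, and at most one solution is congruent to $y^0$. ∎

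**3.2.4.** We digress to the additive equations for $n=m=1$. In this paragraph only, $h=t_1+t_2$, and the ground field consists of Puiseux series in $z$ over $\overline{\mathbb Q(t_1,t_2)}$. Up to sign conventions, the Bethe equations of [S] require
$$y\,Q(y-t_1)Q(y-t_2)Q(y+h)+z\,(y+h)\,Q(y+t_1)Q(y+t_2)Q(y-h)=0\tag{3.8}$$
at each root $y$ of $Q$. A solution is *fully admissible* if its roots are distinct and none of these factors vanishes. Schimpf constructs one for each partition of $d$.

**Theorem 3.5** (Schimpf's conjecture). *There are no other fully admissible solutions.*

*Proof.* We construct polynomials $T_l$ with $T_0=Q$ and
$$T_l(u-h)Q(u)-z^lT_l(u)Q(u-h)=u\,Q(u-t_2)\,T_{l-1}(u-t_1).\tag{3.9}$$
Suppose $T_{l-1}$ is known. At each root $y$ of $Q$,
$$T_{l-1}(y-t_1)Q(y+t_2)=z^{l-1}T_{l-1}(y+t_2)Q(y-t_1).$$
This is trivial for $l=1$. For $l>1$ it is the previous case of (3.9) at $u=y+t_2$.

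Divide the right side of (3.9) by $Q(u)Q(u-h)$. The result has only simple poles. By the last display and (3.8), its residue at $y$ is $-z^l$ times its residue at $y+h$. So it equals $S(u-h)-z^lS(u)$ with $QS$ a polynomial, and we set $T_l=QS$.

The equations are symmetric in $t_1,t_2$, so $Q$ is regular in the additive sense. The proof of Proposition 3.4 now applies, with $\operatorname{div}$ taken in the additive group modulo $\mathfrak m$, and with Gauss norms on unit discs of arbitrary centre. It leaves at most one solution for each partition. ∎

## 4 Independence of preferred direction

### 4.1 The setup

**4.1.1.** A *state* is a quadruple $(X,Y,v,w)$ of two invertible $d\times d$ matrices, a column vector and a row vector, such that
$$XY-hYX=vw.\tag{4.1}$$
The group $\mathrm{GL}_d$ acts on states by change of basis. Two states, labelled $L$ and $R$ for left and right, are *joined across a D-mark* of weight $a$ if
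$$X_L=X_R=X,\quad v_R=(X-a)v_L,\quad w_L=t_3w_R(hX-a),\quad Y_L=t_3(Y_R-v_Lw_R).\tag{4.2}$$
They are *joined across an N-mark* of weight $b$ if
$$Y_L=Y_R=Y,\quad v_L=(Y-b)v_R,\quad w_R=t_1w_L(Y/h-b),\quad X_R=t_1(X_L+h^{-1}v_Rw_L).\tag{4.3}$$
Together with (4.1), these relations imply respectively
$$(X-a)Y_L=t_3Y_R(hX-a),\qquad (Y-b)X_R=t_1X_L(Y/h-b).\tag{4.4}$$
We do not assume that $X-a$ or $Y-b$ is invertible.

**Definition 4.1.** A *necklace* for $\mathcal D$ assigns an isomorphism class of states to each of the $n+m$ segments of the circle. The two classes adjacent to any mark must have representatives joined across it.

**4.1.2.** Necklaces have two symmetries.

**Lemma 4.2.**

1. *The map $(X,Y,v,w)\mapsto(Y,X,v,-w/h)$ is a bijection from necklaces for $\mathcal D$ to necklaces for $\mathcal D^!$.*
2. *The map $(X,Y,v,w)\mapsto(X^T,(Y^{-1})^T,(wY^{-1})^T,(Y^{-1}v)^T)$ produces a necklace for the reversed circle, with $t_1,t_2$ swapped and $b_j$ replaced by $1/(hb_j)$. The variable $z_j$ attached to each vertex is unchanged.*

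*Proof.* The first map, combined with $L\leftrightarrow R$, $t_1\leftrightarrow t_3$ and $h\mapsto h^{-1}$, preserves (4.1) and interchanges (4.2) with (4.3).

The second map preserves (4.1). At a D-mark, the new relations follow from (4.4) and
$$Y_R^{-1}=t_3\big(Y_L^{-1}-Y_L^{-1}v_Lw_RY_R^{-1}\big).$$
At an N-mark, first act on the right state by $-t_1bY\in\mathrm{GL}_d$. The two relations for the vectors then follow by substitution. The last relation is the transpose of $X_LY=t_2YX_R-bv_Rw_L$, multiplied by $Y^{-1}$ on the right before transposing. ∎

### 4.2 Choosing a direction

**4.2.1.** The matrix $X$ does not change across D-marks, so it has one characteristic polynomial $Q_j$ on each vertex $j$. We make $X$ the preferred direction by recording these polynomials.

**Theorem 4.3.** *Over $\Omega$, taking the spectra of $X$ is a bijection from necklaces to admissible solutions of the Bethe equations. These solutions are exactly the $y^\lambda$, for $\lambda\in\Pi_d$.*

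The proof takes up this subsection. The main point is to exclude necklaces with degenerate spectra.

**4.2.2.** Fix a state. A *pair* $\sigma=(p,f)$ consists of a polynomial and a row vector. It represents the function
$$\sigma(u)=p(u)+f(u-X)^{-1}v.$$
The rule $u\cdot(p,f)=(up+fv,\,fX)$ makes pairs an $\Omega[u]$-module, compatibly with the functions they represent.

Set $\operatorname{res}\sigma=f$ and $\operatorname{ev}\sigma=w\,p(hX)-fY$. By (4.1), for every polynomial $q$,
$$\operatorname{res}(q\sigma)=(\operatorname{res}\sigma)\,q(X),\qquad \operatorname{ev}(q\sigma)=(\operatorname{ev}\sigma)\,q(hX).\tag{4.5}$$
A function has *type* $\tau$ if it is represented by a pair with $\operatorname{ev}\sigma+\tau\operatorname{res}\sigma=0$. This is a multiplicative analogue of Wilson's wave functions [W].

At an N-mark we have $t_2X_R=hX_L+v_Rw_L$. The determinant formula for rank-one perturbations gives
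$$\begin{aligned}\varphi(u)&:=\frac{\det(u-t_1X_L)}{\det(u-X_R)}=1+t_2^{-1}w_L(u-X_R)^{-1}v_R,\\ \psi(u)&:=\frac1{\varphi(u/t_2)}=1-w_L(u-hX_L)^{-1}v_R.\end{aligned}\tag{4.6}$$

**Lemma 4.4.**

1. *At a D-mark, if $\sigma$ has type $\tau$ on the left, then $(u-a)\sigma$ has type $\tau/t_3$ on the right.*
2. *At an N-mark, $\varphi$ has type $hb$ on the right.*
3. *At an N-mark, let $\sigma$ have type $\tau\notin bh^{\mathbb Z}$ on the left. Then there is a function $S$ such that $\det(u-X_L)S(u)$ is a polynomial,*
$$\frac\tau h\,S(u/h)-b\,S(u)=\sigma(u)\psi(u),$$
*and $\varphi(u)S(u/t_1)$ has type $\tau$ on the right.*

*Proof.* (1) Let $\sigma=(p,f)$ and $p'=(u-a)p+fv_L$. On the right, the pair $(p',f)$ represents $(u-a)\sigma$. By (4.2),
$$f(t_3Y_R-\tau)=w_Lp(hX)+t_3(fv_L)w_R=t_3w_R\,p'(hX).$$

(2) By (4.3), the pair $(1,w_L/t_2)$ satisfies $t_2^{-1}w_L(Y-hb)=w_R$.

(3) Write $X=X_L$ and $\sigma=(p,f)$. Equation (4.1) gives
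$$(u-X)^{-1}v_Lw_L(u-hX)^{-1}=(u-X)^{-1}Y-Y(u-hX)^{-1}.$$
Using also $v_L=(Y-b)v_R$ and $f(Y-\tau)=w_Lp(hX)$, we obtain
$$\sigma\psi=\tilde p(u)-b\,f(u-X)^{-1}v_R+\tau f(u-hX)^{-1}v_R,$$
where $\tilde p$ is the polynomial part of $p\psi$. Choose the polynomial $q$ with $\frac\tau hq(u/h)-bq(u)=\tilde p(u)$. Then $S=q+f(u-X)^{-1}v_R$ has the first two properties.

We have $\varphi(u)(u-t_1X)^{-1}v_R=(u-X_R)^{-1}v_R$. So on the right, $\varphi(u)S(u/t_1)$ is represented by
$$q(u/t_1)\cdot(1,w_L/t_2)+(0,t_1f).$$
By (4.5) and part (2), the value of $\operatorname{ev}+\tau\operatorname{res}$ on this pair is
$$t_1\big(w_L\,\tilde p(t_2X_R)-w_L\,p(hX)\big).$$
To see that it vanishes, start from the identity
$$\psi(u)\,w_L(u-t_2X_R)^{-1}=w_L(u-hX)^{-1}.$$
Multiply by $p(u)$ and compare the coefficients of $u^{-1}$ at infinity. ∎

**4.2.3.** It follows that *the tuple $(Q_j)$ of any necklace is regular*. Write $\varphi_j,\psi_j$ for the functions (4.6) at the N-mark $j$, so that $F_j=\Lambda_j\varphi_j\psi_{j+1}$.

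Start just to the right of the N-mark $j$, with the function $\varphi_j$ of type $hb_j$. Crossing the D-marks of vertex $j$ gives $\Lambda_j\varphi_j$, of type $\tau=hb_jt_3^{-m_j}$. Since $hb_{j+1}/\tau=z_j$, part (3) of the lemma produces a nonzero multiple of $S_{j,1}$. It shows that $Q_jS_{j,1}$ is a polynomial, and that $\varphi_{j+1}(u)S_{j,1}(u/t_1)$ has type $\tau$.

Continuing around the circle gives (3.6) for every $l$, with $Q_{j+l-1}S_{j,l}$ a polynomial. So $(Q_j)$ is right regular. Lemma 4.2(2) gives the other half of regularity.

**4.2.4.** Suppose that $X=\operatorname{diag}(y_\alpha)$, where the $y_\alpha$ are distinct and $y_\alpha\ne hy_\beta$. Then (4.1) forces $Y_{\alpha\beta}=v_\alpha w_\beta/(y_\alpha-hy_\beta)$. The numbers $\gamma_\alpha=v_\alpha w_\alpha$ are nonzero because $Y$ is invertible. Hence $(y,\gamma)$ are local coordinates on the space of isomorphism classes of states.

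**Lemma 4.5.** *Consider states whose spectra come from an admissible tuple. They can be joined across a D-mark if and only if*
$$\gamma_{L,\alpha}=t_3\,\frac{hy_\alpha-a}{y_\alpha-a}\,\gamma_{R,\alpha}.$$
*Let $y,y'$ be the left and right spectra at an N-mark. The states can be joined across it if and only if*
$$\gamma_{L,\alpha}=hb\,\frac{Q_R(t_1y_\alpha)\,Q_L(y_\alpha/h)}{Q_L'(y_\alpha)\,Q_R(y_\alpha/t_2)},\qquad \gamma_{R,\beta}=-hb\,\frac{Q_L(y'_\beta/t_1)\,Q_R(hy'_\beta)}{Q_R'(y'_\beta)\,Q_L(t_2y'_\beta)}.\tag{4.7}$$

*Proof.* The first statement is immediate from (4.2).

At an N-mark, write the relation $v_L=(Y-b)v_R$ in an eigenbasis of $X_L$. It becomes
$$b\,(v_R)_\alpha=-\psi(y_\alpha)\,(v_L)_\alpha.\tag{4.8}$$
Multiplying by $(w_L)_\alpha$ gives $\gamma_{L,\alpha}\psi(y_\alpha)=b\operatorname{Res}_{hy_\alpha}\psi$. In an eigenbasis of $X_R$, Lemma 4.4(2) likewise gives $\gamma_{R,\beta}\,\varphi(hy'_\beta)=-hb\operatorname{Res}_{y'_\beta}\varphi$. These are the two formulas (4.7).

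For the converse it is enough to exhibit one joined pair of states with the given spectra. Let $\mathbf 1$ be the column of ones, and define the invertible Cauchy matrices
$$C^+_{\alpha\beta}=\frac1{y'_\beta-t_1y_\alpha},\qquad C^-_{\alpha\beta}=\frac1{y_\alpha-t_2y'_\beta}.$$
Take
$$\begin{gathered}X_L=\operatorname{diag}(y),\qquad X_R=C^+\operatorname{diag}(y')(C^+)^{-1},\qquad Y=-t_2b\,C^-(C^+)^{-1},\\ v_R=\mathbf 1,\qquad w_L=t_2\mathbf 1^T(C^+)^{-1},\end{gathered}\tag{4.9}$$
and define $v_L,w_R$ by (4.3). The last relation of (4.3), and (4.1) for both states, follow from
$$C^+\operatorname{diag}(y')-t_1X_LC^+=\mathbf 1\mathbf 1^T=X_LC^--t_2C^-\operatorname{diag}(y').\qquad∎$$

**4.2.5.** Write $\gamma^j_L,\gamma^j_R$ for the functions (4.7) at the N-mark $j$. Comparison with (3.1) gives
$$P_{j\alpha}=t_3^{m_j}\,\frac{\Lambda_j(hy_{j\alpha})}{\Lambda_j(y_{j\alpha})}\,\frac{\gamma^{j+1}_{L,\alpha}}{\gamma^j_{R,\alpha}}.\tag{4.10}$$
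By Lemma 4.5, necklaces with admissible spectra therefore correspond bijectively to admissible Bethe solutions. In particular, each $y^\lambda$ comes from a necklace, so its tuple is regular.

Now take any necklace. Its tuple is regular by 4.2.3. By Proposition 3.4, it equals the tuple of some $y^\lambda$, and so it is admissible. This proves Theorem 4.3. ∎

### 4.3 A second explicit formula

**4.3.1.** Let $\mathbb F$ be the algebraic closure of $\mathbb F_0=\mathbb Q(t_i^{1/2},a_k,b_j)$. The admissible solutions form a variety over $\mathbb F_0$ with finitely many $\Omega$-points. So all necklaces are defined over $\mathbb F$.

Theorem 4.3 also applies to $\mathcal D^!$, through a different embedding of $\mathbb F$ into Puiseux series. By Lemma 4.2(1), both the $X$-spectra and the $Y$-spectra of every necklace are admissible. In particular, $X-a$ and $hX-a$ are invertible at each D-mark, and $Y-b$ and $Y-hb$ are invertible at each N-mark.

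By (4.2)–(4.4), crossing a mark is therefore a $\mathrm{GL}_d$-equivariant local isomorphism of the space of states. Going once around the circle to the right produces two objects:

- the unique $G\in\mathrm{GL}_d$ carrying the initial state to the final one;
- the differential $\Phi$ of the return map on the $2d$-dimensional space of isomorphism classes.

Their conjugacy classes depend neither on the starting segment nor on a preferred direction. The bijection of Lemma 4.2(1) inverts both.

**4.3.2.** Write $X_k$ for the matrix $X$ at the D-mark $k$, and $Y_j$ for the matrix $Y$ at the N-mark $j$. Define
$$\Gamma=\det G\cdot\frac{\prod_j(t_1^{1/2}b_j)^d}{\prod_k(t_3^{1/2}a_k)^d},$$
$$\Theta=\det(1-\Phi)\prod_k\det\big(t_4^{1/2}(a_kX_k^{-1}-1)\big)\prod_j\det\big(t_2^{1/2}(b_jY_j^{-1}-1)\big).$$

**Theorem 4.6.** *For every necklace, $\det\Phi=1$ and*
$$\begin{aligned}WH^{g-1}={}&\prod_k\Big(\frac{\det Y_L}{\det Y_R}\Big)^{\deg A_k}\det\Big({-\frac{h^{1/2}X_k}{a_k}}\Big)^{-\chi(L_3)}\\&\times\prod_j\Big(\frac{\det X_R}{\det X_L}\Big)^{\deg B_j}\det\Big({-\frac{Y_j}{h^{1/2}b_j}}\Big)^{-\chi(L_1)}\\&\times\big((-1)^{dn}\Gamma\big)^{-\chi(L_1L_2)}\big((-1)^{d(n-1)}\Theta\big)^{g-1}.\end{aligned}\tag{4.11}$$
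*In each factor, $L$ and $R$ refer to the two sides of the mark in question.*

**4.3.3.** We first deduce Theorem 2.2. By Proposition 3.1 and Theorem 4.3, $Z_d(\mathcal D)$ is the sum of (4.11) over all necklaces. This sum is Galois invariant, so it lies in $\mathbb F_0$.

Apply the bijection of Lemma 4.2(1). It interchanges the first two lines of (4.11). It inverts $\Gamma$, while $\chi(L_3L_4)=-\chi(L_1L_2)$ by Serre duality. It preserves $\Theta$, because $\det(1-\Phi^{-1})=\det(1-\Phi)$ for a matrix of even size and determinant one.

Only the signs in the last line change. Their ratio is
$$(-1)^{d(n+m)(\chi(L_1L_2)+g-1)}=(-1)^{d(n+m)\deg(L_1L_2)},$$
as claimed. It remains to prove Theorem 4.6.

**4.3.4.** In (3.2), substitute
$$\chi(L_2)=\chi(L_1L_2)-\chi(L_1)+1-g,\qquad \chi(L_4)=-\chi(L_1L_2)-\chi(L_3)+1-g .$$
The factor raised to the power $\deg A_k$ is $t_3^d\det(hX_k-a_k)/\det(X_k-a_k)$. By (4.4) it equals $\det Y_L/\det Y_R$. The factor raised to the power $\deg B_j$ is $\delta_j/\delta_{j-1}=\det X_R/\det X_L$.

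What remains is $U_1^{-\chi(L_1)}U_3^{-\chi(L_3)}U_{12}^{-\chi(L_1L_2)}U^{g-1}$, where
$$U_1=\prod_j\frac{R_j^+}{R_j^-},\qquad U_3=\prod_k(-h^{1/2})^dx_k,$$
$$U_{12}=\prod_j\frac{R^-_j}{R^0_j}\prod_kt_4^{-d/2}x_k^{1/2}J_k,\qquad U=H\prod_j\frac{R_j^-}{\Delta_j}\prod_kt_4^{d/2}x_k^{-1/2}I_k .$$
The factor $U_3$ already has the required form. We treat the other three in turn.

**4.3.5.** At the N-mark $j$, Cauchy's determinant formula gives
$$\det C^+=\frac{(-1)^d\,t_1^{-d/2}\,\varpi_j}{R_j^+},\qquad \det C^-=\frac{(-1)^d\,t_2^{-d/2}\,\varpi_j}{R_j^-},\tag{4.12}$$
where
$$\varpi_j=(\delta_{j-1}\delta_j)^{-d/2}\prod_{\alpha<\beta}(y_\alpha-y_\beta)(y'_\beta-y'_\alpha),\qquad \prod_j\varpi_j=\prod_j\frac{\Delta_j}{\delta_j}.$$
By (4.9), $\det Y_j=(-h^{1/2}b_j)^dR_j^+/R_j^-$. This identifies $U_1$.

**4.3.6.** For a state, put $\mathsf K=\det(v,Xv,\dots,X^{d-1}v)$. This is nonzero for the states of a necklace, and $\det G$ is the product of $\mathsf K_R/\mathsf K_L$ over all marks. At a D-mark the ratio is $\det(X_k-a_k)$.

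At an N-mark, the image of $X_R-t_1X_L$ is spanned by $v_R$. So we may replace $X_R$ by $t_1X_L$ in $\mathsf K_R$. Then (4.8) gives
$$\frac{\mathsf K_R}{\mathsf K_L}=\frac{t_1^{d(d-1)/2}}{(-b_j)^d}\prod_\alpha\psi(y_\alpha)=\frac1{(-t_1^{1/2}b_j)^d}\,\frac{R_j^-}{R^0_{j-1}}\Big(\frac{\delta_j}{\delta_{j-1}}\Big)^{d/2}.$$
We also have
$$t_4^{-d/2}x_k^{1/2}J_k=t_3^{d/2}\det(hX_k/a_k-1)=\frac{\det(X_k-a_k)}{(t_3^{1/2}a_k)^d}\cdot\frac{\det Y_L}{\det Y_R}.$$
The ratios of the $\delta_j$ cancel around the circle, and so do the ratios of $\det Y$. Hence $U_{12}=(-1)^{dn}\Gamma$.

**4.3.7.** The last step is a discrete Hill formula; compare [BT]. Differentiating (4.7) gives
$$M_j:=\frac{\partial\log\gamma^j_L}{\partial\log y'}=(C^++t_2C^-)\operatorname{diag}(y'),\qquad \frac{\partial\log\gamma^j_R}{\partial\log y}=-M_j^T .$$
By (4.9), $C^++t_2C^-=-t_2(b_jY_j^{-1}-1)C^-$. Together with (4.12), this yields
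$$\prod_j\det M_j=\prod_j\frac{\Delta_j}{R_j^-}\det\big(t_2^{1/2}(b_jY_j^{-1}-1)\big)\ne0.\tag{4.13}$$

Let $\mathbf y_j$ and $\mathbf p_j$ be the differentials of $\log y$ and $\log\gamma$ on the first segment of vertex $j$. Consider the vectors of linear forms
$$\mathbf e_j=d\log\Big(\frac{\Lambda_j(hy_j)}{\Lambda_j(y_j)}\,\gamma_L^{j+1}\Big)-\mathbf p_j,\qquad \mathbf f_j=\mathbf p_j-d\log\gamma^j_R .$$
By (4.10), $\mathbf e_j+\mathbf f_j=d\log P_j$. So the system $(\mathbf e_j,\mathbf f_j)_j$, in the variables $(\mathbf y_j,\mathbf p_j)_j$, has determinant $H$.

Let $\Phi_j$ be the differential of the passage from the first segment of vertex $j-1$ to that of vertex $j$. By Lemma 4.5, its graph is cut out by $\mathbf e_{j-1}=\mathbf f_j=0$. For $n=1$, we keep the two sets of variables distinct at this stage. The matrices of $(\mathbf e_{j-1},\mathbf f_j)$ with respect to $(\mathbf y_j,\mathbf p_j)$ and $(\mathbf y_{j-1},\mathbf p_{j-1})$ are
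$$\begin{pmatrix}M_j&0\\ *&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}*&-1\\ M_j^T&0\end{pmatrix}.$$
Both have determinant $\det M_j$. Hence $\det\Phi_j=1$ for each $j$, and $\det\Phi=1$.

The pair $(\mathbf e_{j-1},\mathbf f_j)$ is the first of these matrices applied to $(\mathbf y_j,\mathbf p_j)-\Phi_j(\mathbf y_{j-1},\mathbf p_{j-1})$. So the system $(\mathbf e_{j-1},\mathbf f_j)_j$ has determinant $\det(1-\Phi)\prod_j\det M_j$. It differs from the previous system by a cyclic shift of $n$ blocks of size $d$. Therefore
$$H=(-1)^{d(n-1)}\det(1-\Phi)\prod_j\det M_j .$$
Combining this with (4.13) and $x_k^{-1/2}I_k=\det(a_kX_k^{-1}-1)$ gives $U=(-1)^{d(n-1)}\Theta$. This completes the proofs of Theorems 4.6 and 2.2. ∎
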